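# SGD and its parallel speedup limit are optimal in fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stochastic gradient descent finds an $\varepsilon$-stationary point of a smooth nonconvex function with $Q=O(\varepsilon^{-4})$ samples. Lian, Huang, Li and Liu showed that up to about $\sqrt Q$ asynchronous workers speed it up linearly. The known matching lower bounds need a dimension that grows polynomially in $1/\varepsilon$. We prove that both the rate and the worker threshold are optimal among all randomized algorithms in every fixed dimension $d\ge14$. With exact values and gradients, we prove that gradient descent is optimal for every $d\ge7$. On the cube $[0,1]^d$, the setting of Vavasis's 1993 problem, we show that the randomized query complexity is $\Theta(\varepsilon^{-2d/(d+4)})$ for every $d\ge7$. The algorithm attaining this rate improves the best known exponent for every $d\ge3$.

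## 1. Introduction

An *instance* is a function $f(x)=\mathbb E F(x;\xi)$ on $\mathbb R^d$ with $L$-Lipschitz gradient such that
$$f(0)-\inf f\le\Delta,\qquad \mathbb E\nabla F(x;\xi)=\nabla f(x),\qquad \mathbb E|\nabla F(x;\xi)-\nabla f(x)|^2\le\sigma^2 .$$
A query at $x$ returns $F(x;\xi)$ and $\nabla F(x;\xi)$ for a fresh sample $\xi$. The oracle is *exact* if $F=f$.

An algorithm with $P$ workers makes $P$ queries in each of $R$ rounds and then outputs a point $\hat x$. It may choose its queries by any randomized measurable rule from the answers of earlier rounds. It *solves the problem* if, on every instance, $|\nabla f(\hat x)|\le\varepsilon$ with probability at least $1/2$. Write
$$N=L\Delta/\varepsilon^2,\qquad S=1+\sigma^2/\varepsilon^2,\qquad Q=PR .$$
Constants $c,C$, and those implicit in asymptotic notation, depend only on $d$.

### Previous results

SGD needs $O(NS)$ samples [9], and minibatch SGD needs $O(N(1+S/P))$ rounds. Lian et al. [14] proved that asynchronous SGD keeps the serial rate under delays $T\lesssim\sigma^2/\varepsilon^2$. For fixed $L,\Delta,\sigma$ this is $T\lesssim\sqrt Q$. Later work removed the bounded-delay assumption [12, 15] and treated unequal worker speeds [17].

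The matching lower bounds are high-dimensional. For randomized algorithms, Carmon et al. [5] prove $\Omega(N)$ in dimension about $N^2$, and Arjevani et al. [3] prove $\Omega(NS)$ in dimension about $N^2S$. The latter write that it "seems likely" that high-dimensional constructions are "to some extent unavoidable". The parallel lower bounds of [17, 19] also need growing dimension. Drori and Shamir [7] prove lower bounds specific to SGD.

These results leave room for better algorithms when $d$ is fixed and $\varepsilon\to0$, as cutting planes provide in convex optimization. Bubeck and Mikulincer [4] ask whether such an analogue exists. With an exact oracle, the following is known in fixed dimension.

- On $\mathbb R$ the complexity is logarithmic [6]. On $\mathbb R^2$ the deterministic complexity is $\Theta(1/\varepsilon)$ [11].
- Deterministic algorithms that are denied function values need $\Omega(\varepsilon^{-2})$ queries even on $\mathbb R$. Randomization breaks this bound in dimensions one and two [6, 20].
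- On $[0,1]^d$ there are upper bounds $O(\varepsilon^{-2d/(d+2)})$ by Vavasis [18], $\tilde O(\varepsilon^{-2(d-1)/(d+1)})$ by Bubeck and Mikulincer [4], and $O(\varepsilon^{-(d-1)/2})$ by Hollender and Zampetakis [11]. The last is tight for $d=2$.

The complexity in fixed dimension $d\ge3$, with and without constraints, is the first open question of [11].

### New results

**Theorem 1 (stochastic and parallel).** Let $d\ge14$ and $N\ge C$. For all $\sigma\ge0$ and $P\ge1$, every algorithm that solves the problem has
$$R\ \ge\ cN\max\Big\{\frac SP,\ \Big(\frac SP\Big)^{12/(d-1)}\Big\}.$$

Thus the sample complexity is $\Theta(NS)$ in every fixed dimension $d\ge14$, and linear speedup is possible if and only if $P=O(S)$.

The theorem also covers delays. Suppose a method makes $Q\ge T$ queries, and its $k$th query depends only on the first $k-T$ answers. It can be simulated with $P=T$ and $R=\lceil Q/T\rceil$. Hence
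$$Q\gtrsim NS\max\{1,(T/S)^{1-12/(d-1)}\}.$$
So no algorithm improves the order of the rate or of the threshold in [14].

The exponent $12/(d-1)$ cannot be lowered below $1/d$. Indeed, when $\sigma=0$, a single round of $O(N^d)$ grid queries solves the problem.

**Theorem 2 (exact oracle).** Let $d\ge7$ and $N\ge C$. With an exact oracle, the randomized query complexity is $\Theta(L\Delta/\varepsilon^2)$.

On the cube, $x$ is an *$\varepsilon$-KKT point* if $-\nabla f(x)$ is within $\varepsilon$ of the normal cone at $x$.

**Theorem 3 (the cube).** Consider functions on $[0,1]^d$ with $1$-Lipschitz gradient and an exact oracle.

(a) For every $d$, a randomized algorithm finds an $\varepsilon$-KKT point with probability at least $0.9$ using $O(\varepsilon^{-2d/(d+4)})$ queries.

(b) For $d\ge7$ and small $\varepsilon$, every randomized algorithm that succeeds with probability $1/2$ needs $\Omega(\varepsilon^{-2d/(d+4)})$ queries.

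For $d=3$, part (a) improves $\varepsilon^{-1}$ to $\varepsilon^{-6/7}$.

### The idea

In fixed dimension one cannot hide new coordinates, so one hides a path. But with bounded curvature, a valley of depth $h$ has width at least of order $\sqrt h$. A deep valley can therefore be followed in long strides.

We let the valley run through wide flat *lakes*. The floor of a lake starts just above the valley that enters it, so inside the lake the valley is shallow and thin again. It then passes through smaller lakes, and so on through about $\log\log N$ scales. Each lake is large enough to hide its outlet, and small enough to be hidden in its parent. The losses at the different scales are summable, so no logarithms appear.

Paths running against a background flow come from Hirsch, Papadimitriou and Vavasis [10]. Random hidden paths and random warm starts come from local search [1, 2]. The smoothing is that of Lasry and Lions [13]. Hiding progress behind rare samples is from [3], and we implement it with a multilevel estimator in the style of [16].

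## 2. The river and its lakes

Let $d\ge7$, $m=d-1$ and $A=10^4d$. Write points as $(t,y)\in\mathbb R\times\mathbb R^m$, with $y=(y_1,y')$, and call $t$ *time*. Let $e_0,e_1$ be the unit vectors in the $t$ and $y_1$ directions.

Positive parameters $h_j,\theta_j,w_j$ $(0\le j\le J)$ and $\delta_j$ $(1\le j\le J)$ are *admissible* if $h_0\ge A$, $\sum_{j=1}^J\delta_j\le1/A$, and for $1\le j\le J$,
$$A\sqrt{h_j}\le\theta_{j-1}\le w_{j-1},\qquad Aw_{j-1}\le\theta_j\le w_j\le\delta_jh_{j-1},\qquad h_{j-1}\le\delta_jh_j. \tag{1}$$
Fix such parameters, with $J\ge1$, and put
$$H=h_J,\qquad r_j=4\sqrt{h_j},\qquad b_j=100dw_j,\qquad Y_j=[-\theta_j,\theta_j]\times[-w_j,w_j]^{m-1},$$
$$B_j=\Big\lfloor\frac{(1-\delta_j)h_j-4b_j}{h_{j-1}+4b_j}\Big\rfloor .$$
We write $|Y_j|$ for the volume of $Y_j$.

A *lake of rank* $j\ge1$ with *apex* $(t_K,y_K)$ is the convex set
$$K=(t_K,y_K)+\{(t,y):|y|\le t\le h_j,\ y\in10Y_j\}.$$
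Its *window* is $[t_K,t_K+h_j]$, and its *core* is $(t_K,y_K)+[b_j,h_j-b_j]\times6Y_j$. The constraint $|y|\le t$ is redundant for $t\ge b_j/2$. Hence $K$ contains the $2r_j$-neighborhood of its core.

Each lake has a random polygonal *course*, which we describe in coordinates centered at its apex. Below, each $X$ is a new independent uniform point of $Y_j$. Each $Z=(Z_1,Z')$ is a new independent uniform point of $3\theta_je_1+Y_j$. To *rest* means to keep $y$ constant as time increases.

The course starts at $(b_j,0)$. It consists of $B_j$ *slots*, each of duration $h_{j-1}+4b_j$, followed by a *tail*. For $j=1$, a slot is a single segment ending at $y=X$, called a *leaf*. For $j\ge2$, a slot has six parts.

1. **Approach.** Move straight to $y=X$ in time $b_j$.
2. **Inlet.** Rest for time $b_j+b_{j-1}$. Place a *child* lake of rank $j-1$ with its apex on this segment, at time $b_j$ after the segment starts.
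3. Follow the child's course, generated independently.
4. **Outlet.** Increase $y_1$ by $Z_1$ at speed $1/4$.
5. **Sidestep.** Change $y'$ by $Z'$ along a straight line at speed $1/4$.
6. Rest until the slot ends.

Parts 4 and 5 together take time at most $b_j$, so part 6 lasts at least $b_j$. We call parts 2 and 4 the inlet and outlet *of the child*.

The tail is an approach to a new $X$ in time $b_j$, followed by a rest. The duration of this rest is independent and uniform in $[b_j,b_j+\delta_jh_j]$.

Start with a *root* lake of rank $J$ with apex $0$, whose inlet is $(-\infty,b_J]\times\{0\}$. This inlet and the root's course form the *river*.

The *pieces* are all the lakes and all the segments. The root and its inlet are the *base pieces* and have *level* $J+1$. Every other piece is created directly in a slot or the tail of one lake, its *owner*. Its level is the rank of its owner. Its *ancestors* are its owner, that lake's owner, and so on. A lake *starts* at the time of its apex.

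The following facts are immediate from (1).

- The river is the graph of a $\frac14$-Lipschitz map $\gamma:(-\infty,t_{\rm end}]\to\mathbb R^m$, with $t_{\rm end}\le H$.
- The course of a rank $j$ lake $K$, and every piece that $K$ owns, lie in the core of $K$. The course ends in $(t_K,y_K)+[3b_j,h_j-b_j]\times Y_j$.
- The windows and the time intervals of the slots are deterministic. The windows of the children of a rank $j$ lake are at least $4b_j$ apart.

Let $n_j=B_{j+1}\cdots B_J$. This is the number of rank $j$ lakes for $j\ge1$, and the number of leaves for $j=0$. Since $B_jh_{j-1}/h_j\ge1-1000d\delta_j$,
$$n_j\ge H/(2h_j). \tag{2}$$

## 3. The hard function

For a piece $\pi$ put $\pi^+=\pi$, except that for the root $\pi^+$ is the whole cone $\{|y|\le t\}$. For $z=(t,y)$ define
$$\psi_\pi(z)=\begin{cases}\frac12\operatorname{dist}(z,\pi)^2&\text{for a segment},\\[2pt] \frac12\operatorname{dist}(z,\pi^+)^2+2(t-t_\pi)+100&\text{for a lake},\end{cases}\qquad \varphi_\pi(z)=\psi_\pi(z)-t .$$
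Let $q$ be the point of $\pi^+$ nearest to $z$, and let $\rho=|z-q|$. Then $\nabla\varphi_\pi(z)=z-q-e_0$ for a segment, and $\nabla\varphi_\pi(z)=z-q+e_0$ for a lake. Every piece has $\psi_\pi(z)\ge\rho^2/2-2\rho$, and every lake has $\psi_\pi\ge98$.

A *family* $\mathcal S$ is a set of pieces that contains the base pieces and is closed under taking owners. Define
$$\Phi_{\mathcal S}=\min_{\pi\in\mathcal S}\varphi_\pi,\qquad f_{\mathcal S}(x)=\max_z\big(\Phi_{\mathcal S}(z)-|x-z|^2\big).$$
A piece is *active* at $z$ if it attains this minimum.

Each $\varphi_\pi$ has $1$-Lipschitz gradient, so $\Psi=\frac12|\cdot|^2-\Phi_{\mathcal S}$ is convex. The objective defining $f_{\mathcal S}(x)$ is therefore strongly concave, with a unique maximizer $z=z_{\mathcal S}(x)$. Moreover
$$f_{\mathcal S}(x)=|x|^2-\min_z\big(\Psi(z)+\tfrac12|z-2x|^2\big).$$
The Moreau envelope of a convex function is convex with $1$-Lipschitz gradient. It follows that $\nabla f_{\mathcal S}$ is $2$-Lipschitz, and the optimality condition gives
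$$\nabla f_{\mathcal S}(x)=2(z-x)\in\operatorname{conv}\{\nabla\varphi_\pi(z):\pi\text{ active at }z\}. \tag{3}$$

Our hard function $f$ is $f_{\mathcal S}$ for the family of all pieces. Every $\varphi_\pi$ is at least $-H-1$, and the root's inlet gives $f(0)\le1/2$. Hence
$$f(0)-\inf f\le H+2. \tag{4}$$

**Lemma 4.** Let $K\in\mathcal S$ have rank $j$. Let $\pi$ be active at $z$, with nearest point $q$. If $z\in K$, or if $q$ is in the core of $K$, then $|z-q|<r_j$.

*Proof.* Suppose $\rho=|z-q|\ge r_j$. In either case $\operatorname{dist}(z,K)\le\rho-r_j$ and $t-t_K\le h_j+\rho$. Thus $\psi_K(z)\le\rho^2/2-\rho r_j/2+2\rho+3h_j$. Consequently
$$\psi_\pi(z)-\psi_K(z)\ge\rho(r_j/2-4)-3h_j\ge r_j^2/4-3h_j>0,$$
so $\pi$ is not active. ∎

In particular, if a non-base piece is active at $z$, then $z$ lies in all its ancestors. Also, by (3), if $K\in\mathcal S$ has rank $j$, then
$$z_{\mathcal S}(x)\in K\quad\Longrightarrow\quad|\nabla f_{\mathcal S}(x)|\le2r_j\ \text{ and }\ |x-z_{\mathcal S}(x)|\le r_j. \tag{5}$$

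Say that $x$ is *near* a piece of level $j\le J$ if it is within distance $2r_j$ of that piece.

**Lemma 5 (locality).** Let $\mathcal S\subset\mathcal S'$ be families.

(i) If $x$ is near no piece of $\mathcal S'\setminus\mathcal S$, then $f_{\mathcal S}=f_{\mathcal S'}$ in a neighborhood of $x$.

(ii) If all pieces of $\mathcal S'\setminus\mathcal S$ have level $j$, then $|\nabla f_{\mathcal S}-\nabla f_{\mathcal S'}|\le4r_j$ everywhere.

*Proof.* Put $z=z_{\mathcal S}(x)$ and $z'=z_{\mathcal S'}(x)$. Suppose that at one of these two points no piece of $\mathcal S'\setminus\mathcal S$ is active for $\mathcal S'$. Then $\Phi_{\mathcal S}=\Phi_{\mathcal S'}$ around that point, so it maximizes both concave objectives. The two functions then have the same value and gradient at $x$.

Otherwise such a piece is active at each of $z$ and $z'$.

(i) Let $\pi$ be such a piece at $z$. Among $\pi$ and its ancestors, let $\pi'$ be the one of highest level $j$ that is outside $\mathcal S$. By Lemma 4, $z$ is within $r_j$ of $\pi'$. Hence $z$ lies in the owner of $\pi'$, which belongs to $\mathcal S$. By (5), $x$ is near $\pi'$, a contradiction. Finally, the hypothesis of (i) is an open condition on $x$.

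(ii) Each of $z,z'$ lies in a rank $j$ lake belonging to $\mathcal S$. Apply (5) twice. ∎

The next lemma excludes all unwanted stationary points, including saddles.

**Lemma 6.** If $x$ is not near the last segment of the river, then $|\nabla f(x)|\ge1/4$.

*Proof.* Let $z=(t,y)$ be the maximizer for $x$. By Lemma 4 and (5), the last segment is not active at $z$. By (3), it suffices to find $v$ with $|v|\le3$ and $v\cdot\nabla\varphi_\pi(z)\ge3/4$ for every active $\pi$.

*Step 1: a direction away from the river.* Suppose a segment is active, with nearest point $q=(s,\gamma(s))$. Then $q$ is a nearest point of the whole river. Also $t\le t_{\rm end}$. Indeed, either $q$ is interior to the root's inlet and $t=s$, or Lemma 4 gives $t<s+r_J\le t_{\rm end}-b_J+r_J$.

Put $\rho=|y-\gamma(t)|$ and $u=(0,y-\gamma(t))/\rho$. Set $u=0$ if $\rho=0$ or if no segment is active. With $\alpha=|t-s|$ we have $\alpha\le|z-q|\le\rho$ and $\alpha^2+(\rho-\alpha/4)^2\le\rho^2$. So $\alpha\le\rho/2$, and every active segment satisfies
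$$(u\pm e_0)\cdot(z-q)\ge\rho-5\alpha/4\ge|z-q|/4 .$$
If no lake is active, $v=u-e_0$ works.

Assume from now on that a lake is active. Since lakes have $\psi\ge98$, every active segment has $|z-q|\ge14$. It now suffices to find $v$ with
$$|v|\le3,\qquad \tfrac34\le v\cdot e_0\le\tfrac54,\qquad v\cdot(z-p)\ge0,\qquad v\cdot(z-q)\ge\tfrac14|z-q|, \tag{6}$$
where $p$ ranges over the nearest points of active lakes and $q$ over those of active segments. If $z\in K^+$ for every active lake $K$, take $v=e_0+u$.

*Step 2: the remaining configurations.* Let $K$ be an active lake of rank $j$ with $z\notin K^+$. There is only one such lake. If there were two, neither could be an ancestor of the other, by Lemma 4. Their lowest common ancestor, of rank $i$ say, would have two children within $r_i$ of $z$. This contradicts the separation of the windows.

Center coordinates at the apex of $K$. We claim that the nearest point $q$ of any active segment lies in the relative interior of the inlet or the outlet of $K$.

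First, $q$ is not in the core of $K$, since Lemma 4 would then put $z$ in $K$. This proves the claim for the root. For any other $K$, put $r=r_{j+1}$. The point $z$ lies in the owner of $K$, so both $K$ and $q$ are within $r$ of $z$. Thus $q$ is within $2r$ of $K$. The inlet starts at time $-b_{j+1}<-2r$. From the end of the outlet until the slot ends at time $h_j+2b_{j+1}$, the river has
$$y_1\ge2\theta_{j+1}-\theta_j>10\theta_j+2r .$$
This proves the claim. The inlet and outlet are at least $2b_j>2r$ apart in time, so at most one of them is active.

*Step 3: the outlet is active.* The outlet starts in $[3b_j,h_j-b_j]\times Y_j$. Since $q$ is within $2r$ of $K$, it is reached within time $48\theta_j$ of that start. Hence
$$2b_j\le t\le h_j,\qquad |y'|_\infty\le2w_j,\qquad y_1\ge-2\theta_j .$$
As $z\notin K$, we must have $y_1>10\theta_j$, and $z-p$ is a positive multiple of $e_1$. Also $z-q$ is orthogonal to the outlet's direction $e_0+e_1/4$. Therefore
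$$v=e_0+\frac{e_1}4+\frac{z-q}{4|z-q|}$$
satisfies (6).

*Step 4: the outlet is not active, or $K$ is the root.* Let $p=(p_t,p_y)$ be the nearest point of $K^+$. If $p=0$, then $t\le0$ and the inlet contains $(t,0)$. This would give
$$\psi_K(z)-\psi_{\rm inlet}(z)=t^2/2+2t+100>0,$$
which is impossible since $K$ is active. So $p_t>0$, and $|p_y|\le p_t$.

Both $0$ and $(p_t,0)$ belong to $K^+$. The projection inequality gives $p\cdot(z-p)\ge0$ and $p_y\cdot(y-p_y)\ge0$. The second inequality implies $y\cdot(y-p_y)\ge0$ and $p_y\cdot y\ge0$. If the inlet is active, then $z-q=(0,y)$. Therefore
$$v=p/p_t+(0,y/|y|)$$
satisfies (6), where the last term is omitted if $y=0$. ∎

## 4. The oracle and the information bound

Let $f_j$ be the function of the family of all pieces of level at least $j$, so that $f_1=f$. Given $\sigma$, put
$$\nu_j=\min\{1,(2^{j+2}r_j/\sigma)^2\},$$
with $\nu_j=1$ if $\sigma=0$. This sequence is nondecreasing. For $\xi$ uniform on $[0,1]$, define
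$$F(x;\xi)=f_{J+1}(x)+\sum_{j=1}^J\frac{\mathbf 1\{\xi\le\nu_j\}}{\nu_j}\big(f_j(x)-f_{j+1}(x)\big). \tag{7}$$
This is unbiased, and $F=f$ when $\sigma=0$. By Lemma 5(ii) and Minkowski's inequality,
$$\big(\mathbb E|\nabla F-\nabla f|^2\big)^{1/2}\le\sum_{j:\nu_j<1}4r_j\nu_j^{-1/2}\le\sigma .$$

**Proposition 7.** Put $V_j=\nu_jQ+1$ and
$$\Lambda_j=h_j\frac{|Y_{j-1}|}{|Y_j|}+\frac{h_j^{m/2}}{\delta_{j-1}w_{j-1}^{m-1}},$$
omitting the second term for $j=1$. On the random instance (7), every algorithm satisfies
$$\Pr\big[|\nabla f(\hat x)|<\tfrac14\big]\le\frac{2h_0}H\min\{R+1,V_1\}+C\sum_{j=1}^J\sqrt{\frac{V_j\Lambda_j}H}.$$

*Proof.* Draw the algorithm's random bits and all the samples $\xi$ in advance, independently of the river. Treat the output as one more query, made in round $R+1$ with $\xi=0$.

Call a query *$j$-visible* if its sample satisfies $\xi\le\nu_j$. The expected number of such queries is $V_j$. A query *sees* a piece of level $j\le J$ if it is $j$-visible and near that piece.

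**Reduction to skipped leaves.** For a leaf $\ell$, let $\mathcal S_\ell$ be the family of pieces that start strictly before $\ell$. Let $\tau(\ell)$ be the first round in which a piece outside $\mathcal S_\ell$ is seen. Call $\ell$ *skipped* if $\tau(\ell)$ is finite and, in that round, a piece starting strictly after $\ell$ is seen.

Suppose $|\nabla f(\hat x)|<1/4$. By Lemma 6 the output sees the last segment, so every $\tau(\ell)$ is finite. A leaf that is not skipped is then the latest-starting piece seen in round $\tau(\ell)$. Distinct unskipped leaves thus correspond to distinct rounds, each containing a $1$-visible query. Hence
$$\Pr\big[|\nabla f(\hat x)|<\tfrac14\big]\le\frac{\min\{R+1,V_1\}}{n_0}+\frac1{n_0}\sum_\ell\Pr[\ell\text{ is skipped}], \tag{8}$$
where leaves are indexed by their deterministic time intervals.

**A shadow run.** Fix $\ell$. Call a variable of the construction *fresh* if it is drawn for $\ell$ or later along the river. The family $\mathcal S_\ell$ is determined by the other variables.

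Run the algorithm a second time, with the same random bits and samples, after deleting all pieces outside $\mathcal S_\ell$ from every function in (7). This *shadow run* is independent of the fresh variables. By Lemma 5(i) and the monotonicity of $\nu_j$, a query that sees no deleted piece gets the same answer in both runs. So the two runs make the same queries up to and including round $\tau(\ell)$.

Let $K_1\subset\dots\subset K_J$ be the ancestors of $\ell$. A query that sees a piece also sees all its non-root ancestors. Therefore, if $\ell$ is skipped, then for some $j$ a query in round $\tau(\ell)$ sees a piece that is owned by $K_j$ and starts after $\ell$. There are two types of such pieces.

- Type I, for $j\ge2$: the outlet and sidestep of the slot containing $K_{j-1}$.
- Type II: all others.

Fix a point $x=(t,y)$ and condition on the variables that are not fresh. We bound the probability that $x$ is near a piece of each type. Write $r=r_j$.

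**Type I.** Let $(o_t,o_1,o')$ be the end of the course of $K_{j-1}$. The point $(o_1,o')$ is uniform on a translate of $Y_{j-1}$, and $o_t$ is uniform on an interval of length $\delta_{j-1}h_{j-1}$. These variables and the slot's $Z$ are fresh and independent.

For $x$ to be near the outlet, $o'$ must be within $2r$ of $y'$. Given $o_1$, the time $o_t$ must also lie in an interval of length $O(r)$.

For $x$ to be near the sidestep, three conditions are needed. Given $o_1$, the variable $Z_1$ must lie in an interval of length $4r$. Given $Z'$, the point $o'$ must be within $2r$ of a fixed line. Given all these variables, $o_t$ must lie in an interval of length $O(r)$.

Since $\theta_j\ge w_{j-1}$, the total probability is at most
$$C\Big[\Big(\frac r{w_{j-1}}\Big)^{m-1}+\frac r{\theta_j}\Big(\frac r{w_{j-1}}\Big)^{m-2}\Big]\frac r{\delta_{j-1}h_{j-1}}\ \le\ p_{\rm I}:=\frac{C'h_j^{m/2}}{\delta_{j-1}h_{j-1}w_{j-1}^{m-1}} .$$

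**Type II.** The time $t$ restricts attention to at most two slots of $K_j$, counting the tail as a slot, and hence to $O(1)$ pieces. There are three cases.

- *An approach or a leaf.* Here $y$ must be within $3r$ of a convex combination of the $y$-coordinates of its endpoints, with weights determined by $t$. Each endpoint is translated by its own fresh $X$ or $Z$, and one weight is at least $1/2$. The probability is $O(r^m/|Y_j|)$.
- *The final rest of the slot containing $K_{j-1}$.* Its $y$-coordinate is translated by a fresh $Z$, which gives the same bound.
- *Any other piece.* It is translated by the fresh $X$ of its slot, and its shape is independent of that $X$. Every time slice of its $2r$-neighborhood has volume $O(|Y_{j-1}|)$.

Since $r^m\le|Y_{j-1}|$, the total probability is at most $p_{\rm II}:=C|Y_{j-1}|/|Y_j|$.

**Counting.** Fix $j$ and a type, with probability bound $p$. For type I, let $I_\ell$ be the time interval of the slot containing $K_{j-1}$, and put $n=n_{j-1}$. For type II, let $I_\ell$ be the window of $K_j$, and put $n=n_j$.

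Call a query *relevant* if it is $j$-visible and its time coordinate is interior to $I_\ell$. Only relevant queries can see a piece of the given type. Let $M_\ell$ be their number in the true run. As $\ell$ ranges uniformly over the leaves, $I_\ell$ ranges uniformly over $n$ deterministic intervals with disjoint interiors. So the average of $\mathbb EM_\ell$ is at most $V_j/n$.

Let $k>0$. Suppose $\ell$ is skipped through this $j$ and type, and $M_\ell\le k$. Then one of the first $\lfloor k\rfloor$ relevant queries of the *shadow* run is near a piece of this type. By independence, this has probability at most $kp$. By Markov's inequality, the average probability of such a skip is at most
$$kp+\frac{V_j}{nk}.$$
The best $k$ gives $2\sqrt{V_jp/n}$. By (2), $p/n\lesssim\Lambda_j/H$ for both types. Sum over $j$ and both types, and substitute in (8). ∎

## 5. Proofs of Theorems 1 and 2

**Scaling.** Replace $F(x;\xi)$ by $(50\varepsilon^2/L)\,F(Lx/(10\varepsilon);\xi)$. The mean now has $L$-Lipschitz gradient, and all gradients are multiplied by $5\varepsilon$. By (4), the initial gap is at most $\Delta$ if $H=N/50-2$. An $\varepsilon$-stationary point corresponds to a point with $|\nabla f|\le1/5$.

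We use (7) with $\sigma/(5\varepsilon)$ in place of $\sigma$, so that $\nu_j\lesssim4^jh_j/S$. It remains to choose admissible parameters for each large $H$. We use repeatedly that, for fixed $\lambda>1$, any fixed positive power of $h_0^{\lambda^j}$ dominates $C^{j+1}$ uniformly in $j\ge0$ once $h_0$ is large.

### Proof of Theorem 2

Gradient descent gives the upper bound. For the lower bound, let
$$\lambda=1+\frac2d,\qquad\mu=\frac{d-1}{2(d-2)}.$$
For $d\ge7$ we have $1/2<\mu<\lambda/2$ and $\lambda^2\mu\le243/245<1$. For $0\le j\le J$ set
$$\delta_j=\frac{2^{-\min(j,J-j)}}{4A},\qquad h_{j+1}=\frac{h_j^\lambda}{\delta_j},\qquad\theta_j=A\sqrt{h_{j+1}},\qquad w_j=\frac{h_{j+1}^\mu}{\delta_j}.$$
Here $h_{J+1}$ is only an auxiliary number.

For large $h_0$, the inequality $\mu<\lambda/2$ gives $Aw_{j-1}\le\theta_j$, and $\lambda^2\mu<1$ gives $w_j\le\delta_jh_{j-1}$. The other conditions for admissibility are immediate.

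To arrange $h_J=H$, note that
$$\lambda^{-J}\log h_J=\log h_0+\sum_{i<J}\lambda^{-i-1}\log(1/\delta_i),$$
where the sum is bounded independently of $J$. Fix a large constant $C_0$, choose $J$ with $\lambda^{-J}\log H\in[C_0,\lambda C_0)$, and solve for $h_0$. Then $h_0$ is large enough for admissibility and is bounded above by a constant.

We have $|Y_j|\asymp h_{j+1}^{d/2}\delta_j^{1-m}$. Since $\lambda d/2=d/2+1$,
$$\Lambda_j\lesssim\delta_j^{d/2}+\delta_{j-1}^{m-2}\lesssim\delta_j^2 .$$
With $\sigma=0$, Proposition 7 bounds the success probability by
$$C\frac{Q+1}H+C\sqrt{\frac{Q+1}H}.$$
Success with probability $1/2$ therefore requires $Q\gtrsim H\asymp N$. ∎

For Section 6, replace both $\theta_J$ and $w_J$ by $W=(\theta_Jw_J^{m-1})^{1/m}$. This preserves admissibility and every $\Lambda_j$, and hence the lower bound. Since $\delta_J$ is a constant,
$$W^m\asymp H^{d/2+1}. \tag{9}$$

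### Proof of Theorem 1

Now $m\ge13$. Put $u=P/S$ and $h_0=C_0\max(1,u)^{12/m}$, with $C_0$ large. Assume first that $H/h_0$ exceeds a large constant.

Put $\hat h_j=h_0^{(5/4)^j}$ for $j\ge-1$, and $\delta_j=2^{-j}/A$. Let $J\ge1$ be the largest integer with $\hat h_{J-1}\le\delta_JH$. Set
$$h_j=\hat h_j\ \ (j<J),\qquad h_J=H,\qquad\theta_j=w_j=\delta_j\hat h_{j-1}.$$
Then $h_j\le\hat h_j/\delta_{j+1}$ for all $j\le J$, and $w_{j-1}=\delta_{j-1}\hat h_j^{16/25}$. Since $16/25>1/2$, the parameters are admissible. Direct substitution gives
$$h_j\Lambda_j\le C^j\big(\hat h_j^{\,2-4m/25}+\hat h_j^{\,41/25-7m/50}\big).$$
For $m\ge13$, both exponents are strictly less than $-(m-12)/15$. Hence
$$\sum_j2^j\sqrt{h_j\Lambda_j}\lesssim\hat h_1^{-(m-12)/30}=\sqrt{h_0^{1-m/12}}\le\sqrt{h_0/\max(1,u)} .$$

Put
$$\eta=\frac{h_0}H\big(\min(1,u)R+1\big).$$
Since $V_j\lesssim4^jh_j(uR+1)$, the sum in Proposition 7 is $O(\sqrt\eta)$. The first term there is $O(\eta)$. For $u\ge1$ this follows from the bound $R+1$. For $u<1$ it follows from $V_1\lesssim uR+1$, because $h_1$ is then bounded.

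Success with probability $1/2$ thus forces $\eta\ge c$. As $H/h_0$ is large,
$$R\gtrsim\frac H{h_0\min(1,u)}\asymp N\max\{u^{-1},u^{-12/m}\}.$$

Finally, suppose $H/h_0$ is below the large constant. Since $N\ge C$, this forces $u>1$, and the claim reduces to $R\ge1$. An algorithm with $R=0$ makes no queries, so the case $P=1$ already rules it out. ∎

**Remark (variance reduction).** The proof does not use independence between samples, so it allows queries to share samples in any fixed pattern. Each $f_j-f_{j+1}$ has $4$-Lipschitz gradient. By Minkowski's inequality, the scaled oracle therefore satisfies
$$\mathbb E|\nabla F(x;\xi)-\nabla F(x';\xi)|^2\le\bar L^2|x-x'|^2\quad\text{with}\quad\bar L=2L\sqrt S .$$
So under mean-squared smoothness we get the lower bound $\Omega(\bar L\Delta\sigma/\varepsilon^3)$ for $d\ge14$, whenever $\bar L\Delta\ge C\varepsilon^2\sqrt S$. The $\varepsilon^{-3}$ rate of SPIDER [8] is thus also optimal in fixed dimension.

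## 6. Folding into the cube: proof of Theorem 3(b)

Take the unscaled $f$ from the proof of Theorem 2, with (9). Its random part occupies a long thin cylinder. We coil this cylinder into a box of comparable volume.

Let $\rho=10\sqrt m\,W$ and $f_*=f_{J+1}$. The function $f_*$ is deterministic. By Lemma 5, $f=f_*$ outside $[0,H]\times\{|y|\le\rho\}$. For a large constant $C_1$, put
$$a=C_1\rho,\qquad n=\lceil(8H/a)^{1/d}\rceil,\qquad D=na,\qquad\kappa=D/H,\qquad t_0=2dD .$$
By (9), $D\asymp H^{(d+4)/(2d)}$, and $\sqrt H\ll\rho\ll D\ll H$ as $H\to\infty$. We work in the box
$$\mathcal B=[-3t_0,3t_0]\times[-2D,2D]^m.$$

Three properties of $f_*$ follow from (3).

- For $t\ge\max(t_0,|y|)$ we have $f_*=t+\text{const}$. The maximizer is $x+e_0/2$, where only the root is active, by Lemma 4.
- On the face $t=-3t_0$ of $\mathcal B$ we have $\partial_tf_*=-1$. The maximizer is $(t-\frac12,2y)$. It projects to the root's apex, so only the inlet is active, as in Step 4 of Lemma 6.
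- Everywhere, $\nabla_yf_*$ is a nonnegative multiple of $y$. Indeed, rotational symmetry and (3) give $2(z_y-y)=\alpha z_y$ for some $\alpha\in[0,1]$.

**The curve.** Follow the $t$-axis up to time $t_0+2D$. Then snake through an $n\times\dots\times n$ grid of spacing $a$ with a corner at that point, finishing each layer $t=\text{const}$ before moving to the next. Round the corners smoothly, in a fixed way at scale $a$. The grid part has length at least $2H$, and time is nondecreasing along the curve.

Now add to the time coordinate a smooth nondecreasing function of arclength. This function vanishes up to $t_0+D$, and its slope rises to $\kappa$ by $t_0+3D/2$ and then stays constant. The addition does not decrease the distance between any two points of the curve.

After reparametrizing by arclength, we obtain a curve $\Gamma:(-\infty,2H]\to\mathbb R^d$. It equals $(s,0)$ for $s\le t_0+D$, and afterwards it stays in $[t_0+D,t_0+5D]\times[0,D]^m$. With constants independent of $C_1$,
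$$\Gamma'\cdot e_0\ge\kappa/2,\qquad|\Gamma''|\lesssim a^{-1},\qquad|\Gamma'''|\lesssim a^{-2},\qquad|\Gamma(s)-\Gamma(\tilde s)|\gtrsim\min(|s-\tilde s|,a).$$

Let $O(s)$ be the orthonormal normal frame that is standard on the initial ray and solves $O'=-\Gamma'(\Gamma'')^{\top}O$. Define
$$E(s,y)=\Gamma(s)+O(s)y\quad(|y|\le3\rho),\qquad\text{so that}\qquad\partial_sE=(1-\Gamma''\cdot Oy)\,\Gamma' .$$
For large $C_1$ the scalar factor lies in $[1/2,3/2]$.

The map $E$ is also injective. Two preimages of a point $x$ would have $|s-\tilde s|\lesssim\rho$. But $(x-\Gamma)\cdot\Gamma'$ would vanish at both parameters and be strictly decreasing between them.

Thus $E$ and $E^{-1}$ have first derivatives $O(1)$ and second derivatives $O(1/\rho)$. Moreover $\partial_sE\cdot e_0\ge\kappa/4$, and $E$ is the identity for $s\le t_0+D$.

**The function.** Let $G_0=f_*+\beta(t)$. Here $\beta=0$ for $t\le t_0$, and $\beta'$ rises linearly to $4/\kappa$ on $[t_0,t_0+D]$ and then stays constant. We have $|\beta''|\le4H/D^2\lesssim1$. For $s\ge t_0$,
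$$\partial_s(G_0\circ E)\ge1,\qquad\text{and hence}\qquad G_0\circ E\ge f_* . \tag{10}$$

Let $\chi(s,y)=\chi_1(s)\chi_2(y)$ be a product of standard smooth cutoffs. The factor $\chi_1$ decreases from $1$ to $0$ on $[H,3H/2]$. The factor $\chi_2$ equals $1$ for $|y|\le\rho$ and $0$ for $|y|\ge2\rho$. Define $G=G_0$ outside the image of $E$, and on the image define
$$G\circ E=\chi f+(1-\chi)\,G_0\circ E .$$
Wherever $\chi<1$ we have $f=f_*$. In particular $G=f$ for $t\le t_0$. A query to $G$ can be answered with one query to $f$.

*Smoothness.* On the tube with $s\ge t_0$, both $f$ and $G_0\circ E$ have values $O(H)$ and gradients $O(\sqrt H)$. For $f$ this follows from $-H-1\le f\le f_*$ and $|\nabla f|^2\le4(f-\inf f)$. The first two derivatives of $\chi$ are $O(\rho^{-1})$ and $O(\rho^{-2})$. Since $\rho\ge\sqrt H$, the product and chain rules show that $\nabla G$ is $C$-Lipschitz on $\mathcal B$.

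*No new stationary points.* Outside the tube, $\partial_tG\ge1$ for $t\ge t_0$. Where $\chi=1$, we have $\nabla(G\circ E)=\nabla f$. Where $\chi<1$ and $s\ge t_0$, (10) gives
$$\partial_s(G\circ E)=\chi+(1-\chi)\,\partial_s(G_0\circ E)+\partial_s\chi\,(f_*-G_0\circ E)\ge1 .$$
So any point with $|\nabla G|\le c$ yields, with no further queries, a point with $|\nabla f|<1/4$.

*The boundary.* By the three properties of $f_*$, the outward normal derivative of $G$ is nonnegative on every face of $\mathcal B$. Hence the distance from $-\nabla G$ to the normal cone equals $|\nabla G|$ everywhere in $\mathcal B$.

Rescale $\mathcal B$ coordinatewise to $[0,1]^d$ and divide $G$ by $CD^2$. The resulting function has $1$-Lipschitz gradient. For $\varepsilon\le c/D$, each of its $\varepsilon$-KKT points yields a point with $|\nabla f|<1/4$. Finding one takes $\Omega(H)$ queries, and we may choose $H\asymp\varepsilon^{-2d/(d+4)}$. ∎

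## 7. The matching algorithm: proof of Theorem 3(a)

A *descent step* replaces $x$ by the projection $x^+$ of $x-\nabla f(x)$ onto the cube. If $|x^+-x|\le\varepsilon/2$, then $x^+$ is an $\varepsilon$-KKT point and we stop. Otherwise $f$ decreases by at least $\varepsilon^2/8$. In both cases $f\le f(x)$ on the whole segment $[x,x^+]$. These are the standard projected-gradient inequalities.

Divide the cube into $n^d$ equal closed cells, with $M=(n+1)^d$ vertices, and put $\omega=d/(8n^2)$. Round a point $x$ of a cell to a random vertex of that cell with mean $x$. Smoothness then shows that
$$\text{the cell has a vertex }v\text{ with }f(v)\le f(x)+\omega. \tag{11}$$

The algorithm has four steps.

1. Query $\lceil\sqrt M\rceil$ independent uniform vertices, and let $v_0$ be the best. Call a vertex *low* if its value is less than $f(v_0)$. Call a cell low if it has a low vertex.
2. Descend from $v_0$ until reaching $x_1$ with $f(x_1)<f(v_0)-2\omega$. By (11), a cell containing $x_1$ is low.
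3. Explore the connected component $\mathcal C$ of this cell among the low cells, where two cells are adjacent if they intersect. Let $v_1$ be the best vertex of $\mathcal C$.
4. Descend from $v_1$ until stopping.

With probability at least $1-e^{-3}$ there are at most $3\sqrt M$ low vertices. Step 3 then costs $O(\sqrt M)$ queries. Step 2 costs $O(1+\omega/\varepsilon^2)$.

By (11), $f(v_1)<f(v_0)-\omega$. The polygonal path of step 4 has values at most $f(v_1)$, so by (11) every cell it meets is low. The path therefore stays in $\mathcal C$. On $\mathcal C$ we have $f\ge f(v_1)-\omega$, again by (11). So step 4 stops after $O(1+\omega/\varepsilon^2)$ steps.

The total cost is $O(n^{d/2}+(n\varepsilon)^{-2})$. Take $n=\lceil\varepsilon^{-4/(d+4)}\rceil$. ∎

**Corollary 8.** On $\mathbb R^3$ with an exact oracle and $N\ge1$, $O(N^{6/7})$ queries suffice. So gradient descent is not optimal in dimension three.

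*Proof.* Scale so that $L=\varepsilon=1$ and $\Delta=N$. Put $g=f+\frac12\sqrt{1+|x|^2}$. Then $\{g\le g(0)\}\subset\{|x|\le2N+1\}$. Run the algorithm on $g$ over $[-4N,4N]^3$ with accuracy $1/2$, taking $n$ even and adding the origin to the sample. The output has $g\le g(0)$, so it is interior and satisfies $|\nabla f|\le1$. On the unit cube this corresponds to accuracy of order $1/N$. ∎

## 8. What remains open

The smallest dimension in which gradient descent is optimal among randomized algorithms lies between $4$ and $7$. We do not claim that the dimension $14$, or the constant $12$ in Theorem 1, is best possible. On the cube, the randomized complexity for $3\le d\le6$ and the deterministic complexity for $d\ge3$ remain undetermined.
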